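\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\dem}{\paragraph{Proof:}}
\newcommand{\findem}{\hfill$\square$\medskip}

\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\title{Finiteness for forms of linear algebraic groups\\ over a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

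\begin{document}
\maketitle

\paragraph{Abstract.} By a theorem of Borel and Serre, a linear algebraic group over a number field is determined by its localizations up to finitely many possibilities. We settle the corresponding problem over global function fields: the statement holds for every connected linear algebraic group, and it fails for disconnected ones. We also show that a connected linear algebraic group over a finite field has finitely many forms. The proofs rest on a structure theorem for the automorphism group, which in positive characteristic can have infinite dimension.

\paragraph{AMS codes:} 11E72, 20G30, 20G15, 14L15

\section{Introduction}

Let $K$ be a global field and let $G$ be a linear algebraic group over $K$, that is, a smooth affine $K$-group. To what extent do the groups $G_{K_v}$, for $v$ a place of $K$, determine $G$? They need not determine it up to isomorphism. Are there at least only finitely many $K$-groups isomorphic to $G$ over every completion, or over almost every completion?

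Over a number field the answer is yes, by Borel and Serre (\cite{BS}, \S\S 5--7). Their proof has two parts. First, the localization map on $H^1(K,Q)$ has finite fibres for every linear algebraic group $Q$. Second, the automorphism group of $G$ is an extension of a group of arithmetic type by a linear algebraic group. They show in the same way that $G$ has finitely many forms over a field of type (F) and of characteristic zero (see also \cite{CG}, III.4, and the survey \cite{RR}).

Over a global function field, the first part is a theorem of Conrad (\cite{Con}, Theorem 1.3.3), which follows earlier work of Harder, Borel--Prasad and Oesterl\'e. The second part is false: the automorphisms $(x,y)\mapsto(x,y+\sum a_ix^{p^i})$ of $\Ga^2$ already form a group of infinite dimension. Conrad's theorem answers the question when the automorphisms of $G$ are the points of a linear algebraic group. This covers semisimple and pseudo-semisimple groups (\cite{CP}, Chapter 6); see \cite{Ros} for representability results concerning wound unipotent groups. As far as we know, the general case has remained open.

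Our main result is the following (see Theorems \ref{global} and \ref{counter}).

\begin{theo*}
Let $K$ be a global field of characteristic $p>0$.

a) Let $G$ be a connected linear algebraic group over $K$ and let $S$ be a finite set of places. Up to isomorphism, there are only finitely many $K$-groups $G'$ such that $G'_{K_v}\simeq G_{K_v}$ for all $v\notin S$.

b) There are infinitely many pairwise non-isomorphic linear algebraic groups over $K$, of dimension $6$ and with $p^2$ components, which all become isomorphic over each completion of $K$.
\end{theo*}

No reductivity assumption and no restriction on $p$ are made in a). We also extend the theorem on fields of type (F) to positive characteristic, again for connected groups (Theorem \ref{typeF}).

The main tool is the normal subgroup $\cN$ of $\cA=\Aut(G_{K_s})$ formed by the automorphisms $g\mapsto g\,f(g)$, where $f$ is a homomorphism from $G$ to its centre that factors through a product of groups of Witt vectors. We prove that twisting by a cocycle in $\cN$ does not change $G$ when $K$ is infinite. We then prove that $\cA/\cN$ has finite index in the product of an arithmetic group and a linear algebraic group, to which the theorems of Borel--Serre and Conrad apply.

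Section \ref{witt} attaches to a commutative group a sequence of vector groups that detects isomorphisms. Section \ref{vector} studies when an embedding into a vector group extends to an isomorphism. The two statements about $\cN$ are proved in section \ref{aut}. Section \ref{fin} contains the finiteness theorems and the counterexample.

\section{Witt groups and split commutative groups}\label{witt}

Until section \ref{fin}, $K$ is any field of characteristic $p>0$, with separable closure $K_s$, algebraic closure $\bar K$ and Galois group $\Gamma=\Gal(K_s/K)$. A \emph{$K$-group} is an affine group scheme of finite type. Subgroups and kernels are scheme-theoretic.

A unipotent group is \emph{split} if it is a successive extension of copies of $\Ga$. Quotients of split groups are split. A unipotent group that is split over $K_s$ is split over $K$, and a split commutative group killed by $p$ is a \emph{vector group}, that is, isomorphic to some $\Ga^b$ (\cite{CGP}, Theorems B.3.4 and B.2.5).

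Let $R=K[F]$ be the endomorphism ring of $\Ga$. The functor $H\mapsto E(H)=\Hom(H,\Ga)$ is an exact anti-equivalence between subgroups of vector groups and finitely generated left $R$-modules (\cite{DG}, IV, \S3, no.~6). In particular, an additive function on $H$ that vanishes on the common kernel of $x_1,\dots,x_r\in E(H)$ lies in $\sum Rx_i$, and the $x_i$ generate $E(H)$ if and only if this kernel is trivial.

Let $W_n$ be the group of Witt vectors of length $n$, so that $W_n/pW_n=\Ga$. An endomorphism $\sum a_iF^i$ of $\Ga$ lifts to the endomorphism $\sum[a_i]F^i$ of $W_n$. A \emph{Witt group} is a finite product of groups $W_n$.

\begin{defi}
Let $C$ be a commutative $K$-group. Denote by $C(\infty)$ its largest split subgroup, and by $C(n)$ its largest split subgroup killed by $p^n$. For $n\geq1$, set
$$L_n(C)=C(n)/\bigl(C(n-1)+pC(n+1)\bigr).$$
\end{defi}

Since $pC(n)\subset C(n-1)$, the group $L_n(C)$ is a vector group; it is zero for large $n$. These constructions are additive functors of $C$, and by Galois descent they commute with the extension $K_s/K$. For $m\leq n$ we have $W_n(m)=p^{n-m}W_n$, hence
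\begin{equation}\label{layersW}
L_n(W_n)=\Ga,\qquad L_m(W_n)=0\quad(m\neq n).
\end{equation}

\begin{lem}\label{lift}
a) Let $B$ be a smooth commutative $K$-group killed by $p^n$ and let $B'$ be a split subgroup. Every homomorphism $W_n\to B/B'$ lifts to $B$.

b) Let $C$ be a commutative $K$-group. Every homomorphism $\Ga\to L_n(C)$ has the form $L_n(\rho)$ for some $\rho:W_n\to C$.

c) There are finitely many $K$-homomorphisms $\rho_j:W_n\to C$ such that every $K_s$-homomorphism $W_n\to C$ is a sum $\sum\rho_j\circ e_j$, where the $e_j$ are $K_s$-endomorphisms of $W_n$.
\end{lem}

\dem a) By induction we may take $B'=\Ga$. After pulling back, we must split a commutative extension $Y$ of $W_n$ by $\Ga$ that is killed by $p^n$. Such an extension is given by a polynomial $2$-cocycle, and being a coboundary is a $K$-linear condition. So we may assume $K=\bar K$.

Let $\mathbf D$ be the Dieudonn\'e ring. Contravariant Dieudonn\'e theory (\cite{DG}, V, \S1) gives an exact sequence
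$$0\to\mathbf D/\mathbf DV^n\to M\to\mathbf D/\mathbf DV\to0.$$
As $Y$ is smooth and $V^nF^n=p^n=0$, we have $V^nM=0$. Let $m\in M$ lift $1$. The element $Vm$ of $\mathbf D/\mathbf DV^n$ is killed by $V^{n-1}$, so it equals $Vm'$ with $m'\in\mathbf D/\mathbf DV^n$. Then $m-m'$ defines a splitting.

b) Apply a) to the map $C(n)\to L_n(C)$, whose kernel is split.

c) Choose a composition series $C(n)=C^0\supset C^1\supset\dots\supset C^r=0$ with quotients $\Ga$. By a), the projection $W_n\to\Ga=C^j/C^{j+1}$ lifts to $\rho_j:W_n\to C^j$. Any $\rho:W_n\to C$ has image in $C^0$. If it has image in $C^j$, the induced map $W_n\to C^j/C^{j+1}$ comes from an endomorphism of $W_n/pW_n$. Lift the latter to an endomorphism $e_j$ of $W_n$; then $\rho-\rho_je_j$ has image in $C^{j+1}$.
\findem

\begin{lem}\label{degree}
Let $u$ be an endomorphism of a commutative $K$-group $C$. Assume that each $L_n(u)$ is an isogeny, of degree $d_n$. Then $u$ induces an isogeny of $C(\infty)$ of degree at most $\prod d_n^n$. In particular, it induces an automorphism of $C(\infty)$ if all the $L_n(u)$ are automorphisms.
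\end{lem}

\dem Let $v$ be an isogeny of a smooth connected commutative group $Y$ to itself, preserving a subgroup $N$. Then $v$ induces an isogeny of $Y/N$ of degree at most $\deg v$. Indeed, over $\bar K$ it restricts to an isogeny of $N_0=N^0_{\rm red}$, so its degree on $Y/N_0$ divides $\deg v$; and $Y/N_0\to Y/N$ is an isogeny commuting with $v$.

Now put $Y_n=C(n)/C(n-1)$. The exact sequence
$$Y_{n+1}\xrightarrow{\ p\ }Y_n\to L_n(C)\to0$$
shows, by descending induction, that $u$ is an isogeny of $Y_n$ of degree at most $\prod_{m\geq n}d_m$. The lemma follows by multiplying over $n$.
\findem

\section{Ultrapowers and embeddings into vector groups}\label{vector}

We shall obtain bounds on degrees by means of ultrapowers, as in \cite{DS}. Fix a non-principal ultrafilter on $\mathbf N$; the words ``almost all $i$'' refer to it. Let $\Omega$ be the corresponding ultrapower of $K_s$, which is a separably closed field.

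An affine $\Omega$-scheme $Y$ of finite type is defined by finitely many coefficients. Choosing representatives for them gives $K_s$-schemes $Y_i$, and $Y(\Omega)$ is the ultraproduct of the $Y_i(K_s)$. The same notation applies to groups and to morphisms. By spreading out and constructibility (\cite{EGA}, \S9), this operation respects kernels, images and quotients for almost all $i$. Likewise, a geometric property (smoothness, connectedness, the value of the dimension, being a closed immersion or an isomorphism) holds over $\Omega$ if and only if it holds for almost all $i$. The next lemma deals with some properties that are not geometric.

\begin{lem}\label{ultra}
Let $C$ be an $\Omega$-group.

a) If $C'$ is the largest smooth connected subgroup of $C$, then $C'_i$ is the largest smooth connected subgroup of $C_i$ for almost all $i$.

b) If $C$ is commutative, then $C(n)_i=C_i(n)$ and $L_n(C)_i=L_n(C_i)$ for almost all $i$.

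c) Assume $C$ commutative, and let $\pi:C\to W$ be a homomorphism to a Witt group. If $\pi_i$ has a homomorphic section for almost all $i$, then so does $\pi$.
\end{lem}

\dem a) Let $C^\natural$ be the Zariski closure of $C(\Omega)$. It is smooth, with identity component $C'$. For almost all $i$, the group $C^\natural_i$ is smooth and has the same $K_s$-points as $C_i$, so it is the closure of $C_i(K_s)$.

b) Clearly $C(n)_i\subset C_i(n)$. The group $Q=C[p^n]/C(n)$ receives no nonzero homomorphism from $\Ga$, and it suffices to prove the same for almost all $Q_i$. Let $U$ be the largest smooth connected subgroup of $Q[p]$. By a), a homomorphism $\Ga\to Q_i$ has image in $U_i$.

The group $U$ is wound, commutative and killed by $p$. By results of Tits (\cite{CGP}, Proposition B.1.13 and Lemma B.1.7), it is the zero scheme in a vector group of a $p$-polynomial whose principal part has no nontrivial zero over $\Omega$. This condition passes to almost all $U_i$, and it excludes nonconstant maps $\mathbf A^1\to U_i$.

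c) For almost all $i$, the map $L_n(\pi_i)$ has a section, so it is surjective with split kernel. By b), applied to $C$ and to $\ker L_n(\pi)$, the map $L_n(\pi)$ is also surjective with split kernel. It therefore has a section by Lemma \ref{lift} a). By (\ref{layersW}) and Lemma \ref{lift} b), these sections are the maps $L_n(s)$ for a single $s:W\to C$. By Lemma \ref{degree}, $\pi s$ is an automorphism of $W$, and $s(\pi s)^{-1}$ is a section of $\pi$.
\findem

If $K$ is perfect, then $R$ is left and right principal, and the next statement follows from the theorem of Guralnick, Levy and Odenthal \cite{GLO}. We need it for imperfect fields.

\begin{prop}\label{codim2}
Assume $K$ infinite. Let $x,y:H\to\Ga^b$ be two embeddings of a $K$-group of dimension at most $b-2$. Then $y=g\circ x$ for some $g\in\GL_b(R)$.
\end{prop}

\dem We regard $x$ and $y$ as generating $b$-tuples of $E(H)$.

Suppose first that $b=2$, so that $H$ is finite. For large $N$, the module $E(H^0)$ is a module over the local ring $R_N=R/RF^N$. Hence $\GL_2(R_N)$ acts transitively on its generating pairs.

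The map $\GL_2(R)\to\GL_2(R_N)$ is surjective. Indeed, its image contains the elementary matrices, so it suffices to show that it contains $\diag(1,u)$ for every unit $u$. This holds for $u\in K^*$. It also holds for commutators $u=[c,v]$ with $c\in K^*$ and $v\in R_N^*$, because $\diag(v^{-1},v)$ is a product of elementary matrices and
$$[\diag(1,c),\diag(v^{-1},v)]=\diag(1,[c,v]).$$
These units generate $R_N^*$, since $K$ is infinite and
$$[c,1+aF^j]\equiv1+a(c^{1-p^j}-1)F^j\pmod{RF^{j+1}}.$$

We may therefore assume that $x$ and $y$ agree on $H^0$. After applying the same general element of $\GL_2(K)$ to both, $x_1$ and $y_2$ are injective on $H(\bar K)$, so their kernels lie in $H^0$. Then $y_2-x_2\in Rx_1$ and $y_1-x_1\in Ry_2$. Two elementary operations take $(x_1,x_2)$ to $(x_1,y_2)$ and then to $(y_1,y_2)$.

In general put $r=b-2$. We first make general $K$-linear changes of $x$ and of $y$, choosing $x_1,\dots,x_r,y_1,\dots,y_r$ one at a time. For each common kernel $H'$ of a set of functions already chosen, we require the new function to lower $\dim H'$ if it is positive, and to lower $\dim\mathrm{Lie}\,H'$ if it is positive. Since $x$ and $y$ embed $H'$, this excludes finitely many proper subspaces of $K^b$. As a result, any $r$ of these $2r$ functions have a finite common kernel, and any $r+1$ of them have a common kernel whose Lie algebra has dimension at most $1$.

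We show by induction on $j\leq r$ that the orbit of $x$ contains a tuple
$$(y_1,\dots,y_j,x_{j+1},\dots,x_r,s,t).$$
Let $H_j$ be the common kernel of the first $r$ entries. It is finite, and $(s,t)$ generates $E(H_j)$. Suppose $j<r$. A general $K$-linear combination $t'$ of $s$ and $t$ is injective on the geometric points and on the Lie algebra of $H_j\cap\ker y_{j+1}$. So $(y_{j+1},t')$ also generates $E(H_j)$. By the case $b=2$, an element of $\GL_2(R)$ takes $(s,t)$ to $(y_{j+1},t')$ modulo the first $r$ entries. Elementary operations remove the discrepancy, and exchanging $x_{j+1}$ with $y_{j+1}$ completes the induction step. For $j=r$, the same argument replaces $(s,t)$ by $(y_{r+1},y_{r+2})$.
\findem

\begin{prop}\label{extend}
Let $L,L'$ be vector groups of the same dimension, $H\subset L$ a subgroup, and $\beta:L\to L'$ a homomorphism. Say that $\beta$ is \emph{rectifiable} if it agrees on $H$ with an isomorphism $L\to L'$.

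a) Assume that these data are defined over an infinite field $K$. If $\beta$ is rectifiable over $K_s$, it is rectifiable over $K$.

b) Assume that they are defined over $\Omega$. If $\beta_i$ is rectifiable for almost all $i$, then $\beta$ is rectifiable.

c) Assume that they are defined over a finite field, and that $\beta|_H$ is an embedding. Then $\beta$ agrees on $H$ with an isogeny whose degree is bounded in terms of $L$ and $H$ only.
\end{prop}

\dem In a) and b), the map $\beta|_H$ is an embedding. The case $H=L$ is clear, and Proposition \ref{codim2} settles the case of codimension at least $2$. So assume that $H$ has codimension $1$. Let $\mu:L\to\Ga$ and $\mu':L'\to\Ga$ be the quotient maps by $H$ and by $H'=\beta(H)$, and write $\mu'\beta=\gamma\mu$. The maps that agree with $\beta$ on $H$ are the $\beta+y\mu$ with $y:\Ga\to L'$. Such a map is an isomorphism if and only if
\begin{equation}\label{scalar}
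\gamma+\mu'y=c
\end{equation}
for some nonzero scalar $c$.

a) The set of scalars of the form $\mu'y$, with $y$ defined over $K_s$, is $0$ or $K_s$. In the first case the scalar $c$ in (\ref{scalar}) is unique, hence lies in $K$. In the second case we may take $c=1$. For this value of $c$, the solutions $y$ form a torsor under $\Hom_{K_s}(\Ga,H')=\Hom_{K_s}(\Ga,H'(1))$. As $H'(1)$ is a vector group over $K$, this is a $K_s$-vector space with semilinear Galois action. Its $H^1$ vanishes, so there is a solution over $K$.

b) The scalars $c_i$ define an element $c\in\Omega^*$. Apply Lemma \ref{ultra} c) to the second projection
$$\{(z,t)\in L'\times\Ga:\ \mu'(z)=(c-\gamma)(t)\}\longrightarrow\Ga.$$

c) Here $R$ is left and right Euclidean, so $E(H)=R^e\oplus E_0$ with $E_0$ finite. Put $b=\dim L$. Up to an automorphism of $R^b$, every surjection $R^b\to E(H)$ has the form $\id\oplus\pi$ with $\pi:R^{b-e}\to E_0$. So there are finitely many embeddings $H\to\Ga^b$ up to automorphisms of $\Ga^b$, and it suffices to extend each of them to some isogeny.

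Given two surjections $\pi,\pi'$, choose an endomorphism $\lambda$ of $R^{b-e}$ with $\pi\lambda=\pi'$. The centre of $R$ is a polynomial ring over $\F_p$, so it contains elements $z$ of arbitrarily large degree that kill $E_0$. For such a $z$, the map $\lambda+z$ is injective and $\pi(\lambda+z)=\pi'$. Then $\id\oplus(\lambda+z)$ defines the required isogeny.
\findem

\section{Automorphisms of a connected linear group}\label{aut}

In this section $G$ is a connected linear algebraic group over $K$, and $\cA=\Aut(G_{K_s})$. The set $H^1(K,\cA)$ classifies the $K_s/K$-forms of $G$. Let $Z$ be the largest smooth connected unipotent central subgroup of $G_{K_s}$; it is defined over $K$.

Let $G'$ be a $K_s/K$-form of $G$, with corresponding subgroup $Z'$. Denote by $I(G,G')$ the Galois module of $K_s$-homomorphisms $G\to Z'$ that factor through a Witt group. They take values in $Z'(\infty)$. If $\beta:G\to G'$ is a homomorphism and $f$ is a homomorphism from $G$ to the centre of $G'$, their pointwise product $\beta\cdot f$ is a homomorphism. Put $I=I(G,G)$ and
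$$\cN=\{\alpha\in\cA:\ \alpha=\id\cdot f\ \text{for some}\ f\in I\}.$$
Since $I$ is stable under composition with $\cA$ on both sides, $\cN$ is a Galois-stable normal subgroup of $\cA$.

A $K_s$-homomorphism $g:G\to W_n$ induces a map $L_n(g|_Z):L_n(Z)\to\Ga$. Let $H_n\subset L_n(Z)$ be the common kernel of all these maps; it is defined over $K$. By (\ref{layersW}), $L_n(f|_Z)$ vanishes on $H_n$ for every $f\in I(G,G')$.

\begin{lem}\label{ideal}
a) There are finitely many $K$-homomorphisms $\rho_j:W_{n_j}\to Z'$ such that $I(G,G')=\sum_j\rho_j\circ\Hom_{K_s}(G,W_{n_j})$.

b) We have $H^1(K,I(G,G'))=0$.

c) Let $K'=K$ or $\Omega$. For each $n$, let $\delta_n:L_n(Z)\to L_n(Z')$ be a $K'$-homomorphism vanishing on $H_n$. There is a $K'$-homomorphism $f:G\to Z'$, factoring through a Witt group, such that $L_n(f|_Z)=\delta_n$ for all $n$.
\end{lem}

\dem a) If $p^{n_0}$ kills $Z'$, every map $W_n\to Z'$ with $n\geq n_0$ factors through $W_{n_0}$. Now apply Lemma \ref{lift} c) for $n\leq n_0$.

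b) Let $K_1/K$ be finite Galois and let $\theta\in K_1$ have trace $1$. The trace of $[\theta]$ is a unit of $W_n(K)$. Hence the semilinear $W_n(K_1)$-module $\Hom_{K_1}(G,W_n)$ has trivial $H^1$, and in the limit $H^1(K,\Hom_{K_s}(G,W_n))=0$. By a), $I(G,G')$ is a quotient of a finite sum of such modules. The kernel is $p$-primary torsion, so its $H^2$ vanishes because $\mathrm{cd}_p\,\Gamma\leq1$ (\cite{CG}, II.2.2).

c) The maps $L_n(g|_Z)$ form a Galois-stable $K_s[F]$-submodule of $\Hom_{K_s}(L_n(Z),\Ga)$. It is generated by finitely many maps $\mu_j$ defined over $K$. Each $\mu_j$ comes from a homomorphism $g_j:G\to W_n$ defined over $K$: if it comes from $g$, defined over $K_1$, take the trace of $[\theta]g$.

As $\delta_n$ vanishes on the common kernel of the $\mu_j$, we can write $\delta_n=\sum y_j\mu_j$ with $y_j:\Ga\to L_n(Z')$ defined over $K'$. Lift $y_j$ to $\tilde y_j:W_n\to Z'$ by Lemma \ref{lift} b); for $K'=\Omega$, note that $L_n$ commutes with the extension $\Omega/K_s$ by Lemma \ref{ultra} b). By (\ref{layersW}), the map $\sum\tilde y_jg_j$ induces $\delta_n$ on $L_n$ and zero on $L_m$ for $m\neq n$. Take the sum over $n$.
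\findem

\begin{prop}\label{inject}
The map $H^1(K,\cA)\to H^1(K,\cA/\cN)$ is injective if $K$ is infinite. It has finite fibres if $K$ is finite.
\end{prop}

\dem After replacing $G$ by a twist, it suffices to consider the forms $G'$ defined by cocycles in $\cN$. For such a form there is a $K_s$-isomorphism $\alpha:G\to G'$ with $\sigma(\alpha)=\alpha\cdot f_\sigma$, where $(f_\sigma)$ is a cocycle in $I(G,G')$. By Lemma \ref{ideal} b), some $\beta=\alpha\cdot f$ with $f\in I(G,G')$ is defined over $K$. The map $\beta$ sends $Z$ into $Z'$ and induces an isomorphism $G/Z(\infty)\to G'/Z'(\infty)$. Moreover $L_n(\beta|_Z)$ agrees on $H_n$ with the isomorphism $L_n(\alpha|_Z)$.

Assume $K$ infinite. By Proposition \ref{extend} a) and Lemma \ref{ideal} c), we can multiply $\beta$ by a $K$-rational element of $I(G,G')$ so that every $L_n(\beta|_Z)$ becomes an isomorphism. Lemma \ref{degree}, applied to $\alpha^{-1}\beta$, shows that $\beta$ then maps $Z(\infty)$ isomorphically onto $Z'(\infty)$. So $\beta$ is an isomorphism.

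Assume $K$ finite. The same argument with Proposition \ref{extend} c) gives a $K$-isogeny $G\to G'$ whose degree is bounded independently of $G'$. The finitely generated ring $\mathcal O(G)$ has finitely many ideals of a given finite index, so there are finitely many possible kernels.
\findem

We turn to the structure of $\cA/\cN$. Unless otherwise stated, the following objects are taken over $K_s$.

\begin{itemize}
\item Let $X=\Hom(G,\Gm)$, let $\chi:G\to T'$ be the corresponding torus quotient, and let $T$ be the largest central torus of $G$. The map $X\to\Hom(T,\Gm)$ has finite cokernel, as one sees by taking the determinants of the $T$-weight spaces in a faithful representation of $G$. Let $\Delta\subset\GL(X)$ and $\cA^1$ be the image and the kernel of the action of $\cA$ on $X$.

\item Let $c:G\to\GL(\mathcal O_{G,1}/\mathfrak m^N)$ be the conjugation action. Since $G$ is smooth and connected, $\mathcal O(G)$ injects into the completion of $\mathcal O_{G,1}$. We can therefore fix $N$ such that $\ker c$ is the centre of $G$. If $\alpha\in\cA$ acts on $\mathcal O_{G,1}/\mathfrak m^N$ by $u_\alpha$, then
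\begin{equation}\label{conj}
c(\alpha(g))=u_\alpha\,c(g)\,u_\alpha^{-1}.
\end{equation}
The central subgroup $\ker c\cap\ker\chi$ contains no nontrivial torus, so its largest smooth connected subgroup is $Z$.

\item For a connected linear group $Y$, let $A(Y)$ be the quotient of $Y/[Y,Y]$ by its maximal torus, and put $A=A(G)$. Over $\bar K$ there is an isogeny from $A$ to a Witt group $W$ (\cite{GACC}, VII, no.~10). A high Frobenius twist of it is defined over $K_s$. Composing this twist with the relative Frobenius of $A$, we get a $K_s$-isogeny $A\to W$. Let $H$ be its kernel. Thus \emph{a homomorphism $A\to Z$ that vanishes on $H$ defines an element of $I$}.
\end{itemize}

Fix a closed $K$-embedding of $G$ into an affine space. Let $\cA_d$ be the set of $\alpha\in\cA$ such that $\alpha$ and $\alpha^{-1}$ are given by polynomials of degree at most $d$. Such pairs of polynomial maps are parametrized by an affine $K$-scheme $P_d$ of finite type.

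\begin{prop}\label{bounded}
There is an integer $d$ such that $\cA^1\subset\cA_d\,\cN$.
\end{prop}

\dem Otherwise, choose $\alpha_i\in\cA^1$ outside $\cA_i\,\cN$ for each $i$. The matrices $u_{\alpha_i}$ define a matrix $u$ over $\Omega$. Let $Y$ be the largest smooth connected subgroup of
$$\{(g,h)\in G_\Omega\times G_\Omega:\ c(h)=u\,c(g)\,u^{-1},\ \chi(h)=\chi(g)\}.$$
By (\ref{conj}) and Lemma \ref{ultra} a), for almost all $i$ the group $Y_i$ is the direct product of the graph of $\alpha_i$ and of $1\times Z$.

Put $B=A(Y)$. The derived group of $Y$ is the image of a finite product of commutator maps, so $B_i=A(Y_i)\simeq A\times Z$ for almost all $i$. Hence the first projection induces an exact sequence
$$0\to Z_\Omega\to B\to A_\Omega\to0,$$
and $Y=G_\Omega\times_{A_\Omega}B$.

The graphs of the $\alpha_i$ give sections $s_i:A\to B_i$. Their degrees need not be bounded. But $H$ is finite, so their restrictions to $H$ do define a homomorphism $s:H_\Omega\to B$. The map $C=B/s(H)\to W$ has a section for almost all $i$, hence it has one over $\Omega$ by Lemma \ref{ultra} c). Since $B=A_\Omega\times_WC$, we get a section $t:A_\Omega\to B$ extending $s$. It defines a section $g\mapsto(g,\beta(g))$ of $Y\to G_\Omega$. As $t_i-s_i:A\to Z$ vanishes on $H$, the endomorphism $\beta$ of $G_\Omega$ satisfies
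\begin{equation}\label{congr}
\beta_i\in\alpha_i\cdot I\quad\text{for almost all }i.
\end{equation}

It follows that $\beta$ preserves $Z$ and induces an automorphism of $G/Z(\infty)$. Also $L_n(\beta_i|_Z)$ agrees on $H_n$ with an automorphism. By Proposition \ref{extend} b) and Lemma \ref{ideal} c), we can modify $\beta$, keeping (\ref{congr}), so that every $L_n(\beta|_Z)$ is an automorphism. By Lemma \ref{degree}, $\beta$ is then an automorphism of $G_\Omega$. Let $d$ bound the degrees of $\beta$ and $\beta^{-1}$. For almost all $i$ we have $\beta_i\in\cA_d$ and $\alpha_i\in\beta_i\cN$. This is a contradiction for $i\geq d$.
\findem

For $m\geq1$, let $\cT_m$ be the normal subgroup of $\cA$ formed by the automorphisms $\id\cdot f$ with $f\in m\Hom(G,T)$.

\begin{lem}\label{arith}
Let $X_0\subset X$ be the group of characters trivial on $T$, and let $\Delta_0\subset\GL(X)$ be the arithmetic group of automorphisms that fix $X_0$ pointwise. Then $\Delta$ is commensurable with $\Delta_0$, and the image of $\cT_m$ has finite index in $\Delta$.
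\end{lem}

\dem Let $T_1$ be a maximal torus of $G$. Restriction to $T_1$ is injective on $X$. A subtorus of $T_1$ acting trivially on $\mathrm{Lie}\,G$ is central, so $X_0$ lies in the rational span of the weights of $T_1$ on $\mathrm{Lie}\,G$. Up to an inner automorphism of $G_{\bar K}$, which acts trivially on $X$, an element of $\cA$ preserves $T_1$ and permutes these weights. Hence $\cA$ acts on $X_0$ through a finite group, and $\Delta\cap\Delta_0$ has finite index in $\Delta$.

The image of $\cT_m$ lies in $\Delta_0$. Let $m_1$ be the index of $X/X_0$ in $\Hom(T,\Gm)$, and let $\gamma\in\Delta_0$ be congruent to $1$ modulo $mm_1$. The map $\gamma-1:X/X_0\to X$ is induced by a unique $f\in m\Hom(G,T)$. Then $\id\cdot f$ induces $\gamma$ on $X$. It is an automorphism, because by uniqueness the same construction for $\gamma^{-1}$ gives its inverse. So the image of $\cT_m$ contains a congruence subgroup of $\Delta_0$, which proves both assertions.
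\findem

From now on, assume $[K:K^p]<\infty$. If $q$ is a power of $p$, then $K_s^q$ is a separable closure of $K^q$, with Galois group $\Gamma$. For an affine $K$-scheme $Y$, the Weil restriction $R_{K/K^q}Y$ has $Y(K_s)$ as its set of $K_s^q$-points. The following fact is familiar in the model theory of separably closed fields (compare \cite{BD}).

\begin{lem}\label{definable}
Let $Y$ be a linear algebraic group over $K$ and let $\Theta\subset Y(K_s)$ be a Galois-stable subgroup. Assume that $\Theta$ is the image of $P(K_s)$ under a $K_s$-morphism $P\to Y$, with $P$ of finite type. Then, for some $q$, we have $\Theta=Q(K_s^q)$ for a smooth $K^q$-subgroup $Q$ of $R_{K/K^q}Y$.
\end{lem}

\dem We use quantifier elimination for separably closed fields of finite degree of imperfection (\cite{Del}), in the following form. For a definable subset of $K_s^n$, there is a $q$ such that the subset is a Boolean combination of zero sets of polynomials in the coordinates over $K_s^q$. Thus $\Theta$ is the set of $K_s^q$-points of a constructible subset of $R_{K/K^q}Y$.

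Let $Q$ be the Zariski closure of $\Theta$ in this Weil restriction. It is a smooth subgroup, defined over $K^q$ by Galois descent. The constructible subset contains a dense open $U\subset Q$, so $U(K_s^q)\subset\Theta$. For $x\in Q(K_s^q)$, the nonempty smooth scheme $U\cap xU^{-1}$ has a $K_s^q$-point. Hence $x\in\Theta$.
\findem

\begin{theo}\label{structure}
Assume $[K:K^p]<\infty$. There are a power $q$ of $p$, a linear algebraic group $Q$ over $K^q$, and a $\Gamma$-equivariant injective homomorphism
$$\cA/\cN\longrightarrow\Delta\times Q(K_s^q)$$
whose image has finite index.
\end{theo}

\dem \emph{Step 1: a finite test scheme.} Choose an infinitesimal neighbourhood $\Sigma_0$ of $1$ in $G$ such that the span of the matrix coefficients of $c$ injects into $\mathcal O(\Sigma_0)$. The map $G\to T'\times A$ is surjective, hence faithfully flat. So the inverse image of $1\times H$ contains a finite subscheme $\Sigma_1$ such that $\mathcal O(H)\to\mathcal O(\Sigma_1)$ is injective. Let $\Sigma$ be the union of $\Sigma_0$ and of the Galois conjugates of $\Sigma_1$. It is a finite $K$-subscheme of $G$. There is a power $m$ of $p$ such that every character in $mX$ is trivial on $\Sigma$, so $\cT_m$ acts trivially on $\Sigma$.

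Put $Y=R_{\Sigma/K}G$, a linear algebraic group, and consider the central subgroup
$$J=\{f|_\Sigma:\ f\in I\}\subset Y(K_s).$$
The map
$$\iota:\cA\to Y(K_s)/J,\qquad\alpha\mapsto\alpha|_\Sigma,$$
is $\Gamma$-equivariant, and it is constant on the cosets of the normal subgroup $\cN\cT_m$. We claim that
\begin{equation}\label{test}
\alpha\in\cA^1\ \text{and}\ \iota(\alpha)=\iota(\id)\quad\Longrightarrow\quad\alpha\in\cN.
\end{equation}
Indeed, $c\circ\alpha$ and $c$ agree on $\Sigma_0$, hence on $G$ by (\ref{conj}) and the choice of $\Sigma_0$. So $\alpha=\id\cdot f$ for a homomorphism $f:G\to\ker c\cap\ker\chi$. This homomorphism has image in $Z$ and factors through $A$. It agrees on $\Sigma_1$ with some $f'\in I$, so $f-f'$ vanishes on $H$. Therefore $f\in I$.

\emph{Step 2: the group $J$ is algebraic.} Since $[K:K^p]$ is finite, $W_n(\mathcal O(\Sigma_{K_s}))$ has finite length over $W_n(K_s)$. Its submodule formed by the restrictions of homomorphisms $G\to W_n$ is thus finitely generated. By Lemma \ref{ideal} a), $J$ is the image of the $K_s$-points of a Witt group under a morphism to $Y$.

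By Lemma \ref{definable}, there is a power $q_1$ of $p$ such that, with $k=K^{q_1}$, the group $J$ consists of the $k_s$-points of a smooth central subgroup of $R_{K/k}Y$. The quotient by this subgroup is an affine $k$-group whose $k_s$-points are $Y(K_s)/J$. Composing generators of its coordinate ring with $\iota$, we get equivariant functions $\varphi_1,\dots,\varphi_l:\cA\to k_s$ that together determine $\iota$.

\emph{Step 3: a linear representation.} By Lemma \ref{arith}, $\cA^1\cT_m$ has finite index in $\cA$. With Proposition \ref{bounded}, this gives $\cA=\cA_d\,\cN\cT_m$ for some $d$. Put $P=R_{K/k}P_d$.

Let $M$ be the $k_s$-vector space spanned by the functions $\alpha\mapsto\varphi_j(\alpha\beta)$, for $\beta\in\cA$. It suffices to let $\beta$ run over $\cA_d$, and each of these functions is determined by its restriction to $\cA_d$. Now $(\alpha,\beta)\mapsto\varphi_j(\alpha\beta)$ is a regular function on $P\times P$, hence a finite sum of products of a function of $\alpha$ and a function of $\beta$. So $M$ has finite dimension. The group $\Gamma$ acts continuously and semilinearly on $M$, which gives $M$ a $k$-structure. Right translation defines an equivariant homomorphism
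$$r:\cA\to\GL(M),$$
trivial on $\cN\cT_m$. If $r(\alpha)=1$ then $\iota(\alpha)=\iota(\id)$. By (\ref{test}), we obtain $\cA^1\cap\ker r=\cN$.

Evaluations at points of $\cA$ span the dual of $M$. So the matrix coefficients of $r(\beta)$ are linear combinations of functions $\beta\mapsto\varphi_j(\alpha\beta\beta')$, which are regular on $P_{k_s}$. Thus Lemma \ref{definable}, over the field $k$, applies to $r(\cA)=r(\cA_d)$. It gives $r(\cA)=Q(K_s^q)$ for some $q$ and $Q$.

The resulting map $\cA/\cN\to\Delta\times Q(K_s^q)$ is injective. The image of $\cT_m$ has finite index in $\Delta\times1$, and the image of $\cA^1$ has finite index in $1\times Q(K_s^q)$.
\findem

\begin{rema}
In characteristic zero, the group $\cA^1$ is itself algebraic (\cite{BS}, \S5), and no quotient is needed. At the other extreme, for $G=\Ga^b$ in characteristic $p$ we have $\cN=\cA=\GL_b(K_s[F])$.
\end{rema}

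\section{Finiteness theorems}\label{fin}

We use two standard facts. First, if $\mathcal G_1$ is a Galois-stable subgroup of finite index in a discrete $\Gamma$-group $\mathcal G_2$, then $H^1(K,\mathcal G_1)\to H^1(K,\mathcal G_2)$ has finite fibres (\cite{CG}, I.5.4). With Proposition \ref{inject} and Theorem \ref{structure}, this shows that
\begin{equation}\label{fibres}
H^1(K,\cA)\longrightarrow H^1(K,\Delta)\times H^1(K^q,Q)
\end{equation}
has finite fibres when $G$ is connected and $[K:K^p]<\infty$.

Second, an arithmetic group has finitely many conjugacy classes of finite subgroups (\cite{PR}, Theorem 4.3). Let $\Gamma_0$ be a finite quotient of $\Gamma$ through which $\Gamma$ acts on $X$. By Lemma \ref{arith}, the subgroup of $\GL(X)$ generated by $\Delta$ and the image of $\Gamma_0$ is arithmetic, and it contains $\Delta$ with finite index. A class in $H^1(\Gamma_0,\Delta)$ is determined by the $\Delta$-conjugacy class of a homomorphism from $\Gamma_0$ to this subgroup. So $H^1(\Gamma_0,\Delta)$ is finite, as in \cite{BS}, \S3.

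\begin{theo}\label{global}
Let $K$ be a global function field, $S$ a finite set of places, and $G$ a connected linear algebraic group over $K$. The $K$-groups $G'$ such that $G'_{K_v}\simeq G_{K_v}$ for all $v\notin S$ fall into finitely many isomorphism classes.
\end{theo}

\dem Let $v\notin S$. Isomorphisms $G\to G'$ of bounded degree, with inverse of bounded degree, are parametrized by a $K$-scheme of finite type. By Greenberg's approximation theorem \cite{Gre}, such a scheme has a point over the henselization of $K$ at $v$ as soon as it has a $K_v$-point. So $G'$ defines a class in $H^1(K,\cA)$ that is trivial on the decomposition groups of all $v\notin S$. It suffices to show that such classes have finitely many images under (\ref{fibres}).

For an affine group scheme of finite type over a global function field, only finitely many classes in $H^1$ are trivial at all places outside a given finite set (\cite{Con}, Theorem 1.3.3). The global field $K^q$ has the same places and decomposition groups as $K$. So there are finitely many images in $H^1(K^q,Q)$.

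Let $K_1/K$ be a finite Galois extension splitting $X$. A cocycle in $\Delta$ restricts to a homomorphism $\Gal(K_s/K_1)\to\Delta$ with finite image. If its class is locally trivial outside $S$, this homomorphism is trivial by Chebotarev's theorem. The class then comes from the finite set $H^1(\Gal(K_1/K),\Delta)$.
\findem

Recall that a field is \emph{of type (F)} if it is perfect and has finitely many extensions of each degree.

\begin{theo}\label{typeF}
Let $K$ be a field of type (F) and of characteristic $p>0$, for instance a finite field. Every connected linear algebraic group over $K$ has finitely many forms.
\end{theo}

\dem The set $H^1(K,Q)$ is finite by \cite{CG}, III.4.3, Theorem 4. Let $K_1$ be as in the previous proof. Finite subgroups of $\GL(X)$ have bounded order, so a cocycle in $\Delta$ is trivial over an extension of $K_1$ of bounded degree. There are finitely many such extensions. Hence $H^1(K,\Delta)=H^1(\Gamma_0,\Delta)$ for a finite quotient $\Gamma_0$ of $\Gamma$, and the target of (\ref{fibres}) is finite.
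\findem

Over a number field no connectedness assumption is needed. In positive characteristic it cannot be dropped.

\begin{theo}\label{counter}
Let $V=\Ga^3$ and let $G_0=(V\times V)\rtimes(\Z/p)^2$, where $(a,b)$ acts by
$$(x,y)\mapsto(x,\ y+ax+bF(x)).$$
Over every global field $K$ of characteristic $p$, the group $G_0$ has infinitely many pairwise non-isomorphic forms that all become isomorphic over each completion of $K$.
\end{theo}

\dem The centralizer of $F$ in $K_s[F]$ is the commutative polynomial ring $\Lambda=\F_p[F]$. The group $\GL_3(\Lambda)$ acts diagonally on $V\times V$ and trivially on $(\Z/p)^2$, by automorphisms of $G_0$ defined over $\F_p$. So each continuous homomorphism $\rho:\Gamma\to\GL_3(\Lambda)$ defines a form $G_\rho$, with component group $(\Z/p)^2$.

Suppose that a $K$-isomorphism $G_\rho\to G_{\rho'}$ induces the identity on component groups. Over $K_s$ it gives an automorphism of $V\times V$ commuting with $(x,y)\mapsto(0,x)$ and with $(x,y)\mapsto(0,F(x))$. By the first condition, it induces the same automorphism $g$ on the subgroup $0\times V$ and on the quotient $V$. By the second, $g$ commutes with $F$, so $g\in\GL_3(\Lambda)$. Then $g$ conjugates $\rho$ to $\rho'$. Consequently one isomorphism class of groups $G_\rho$ accounts for at most $\#\GL_2(\F_p)$ conjugacy classes of homomorphisms $\rho$. It therefore suffices to find infinitely many non-conjugate $\rho$ whose restrictions to each decomposition group are conjugate.

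Let $K_1/K$ be the constant field extension of degree $p$, and let $v_0$ be a place that splits in $K_1$. By Riemann--Roch, there is a function whose only pole is at $v_0$ and has order prime to $p$. It defines an Artin--Schreier extension $K_2/K$ ramified exactly at $v_0$. Then $\Gal(K_1K_2/K)\simeq(\Z/p)^2$, and all its decomposition groups are cyclic.

For $n\geq1$ put $h_n=1+(F^p-F)^n\in\Lambda$. Let $(i,j)\in\Gal(K_1K_2/K)$ act on $\Lambda^3$ by fixing $e_1,e_2$ and sending
$$e_3\mapsto e_3+(i+jF)e_1+jh_ne_2.$$
This defines a homomorphism $\rho_n$. Its module of coinvariants is $\Lambda\oplus\Lambda/h_n$, so the $\rho_n$ are pairwise non-conjugate. On the other hand, the polynomial $h_n$ takes the value $1$ on $\F_p$. So for $(i,j)\neq(0,0)$ the vector $(i+jF,\,jh_n)$ is part of a basis of $\Lambda^2$. Hence $\rho_n(i,j)$ is conjugate to the transvection $e_3\mapsto e_3+e_1$ for every $n$, and the restrictions of the $\rho_n$ to any cyclic subgroup are conjugate.
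\findem

\begin{rema}
The same group $G_0$ has infinitely many forms over every finite field of characteristic $p$: let the Frobenius act on $\Lambda^3$ by fixing $e_1,e_2$ and sending $e_3$ to $e_3+h_ne_1$. So connectedness is also necessary in Theorem \ref{typeF}.
\end{rema}

\end{document}
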